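\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\overline{\mathcal A}_2}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
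\newcommand{\fu}{\mathfrak u}
\newcommand{\bs}{\backslash}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Yos}{\mathrm{Yos}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Denominators of endoscopic classes for $\Sp_4(\Z)$ and congruences of Yoshida type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be cuspidal eigenforms of level one and weights $2k+j-2$ and $j+2$. We show that, at non-Eisenstein primes larger than the weight of $f$, the denominator of the associated endoscopic classes in the cohomology of $\Sp_4(\Z)$ is the algebraic part of the Rankin--Selberg value $L(f\otimes g,k+j)$. For these primes, this proves the conjecture of Bergstr\"om, Faber and van der Geer on congruences of Yoshida type. It also gives the lower bound for the Selmer group of $f\otimes g$ predicted by Bloch and Kato, with no ordinarity assumption.
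\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The denominator of endoscopic classes for $\Sp_4(\Z)$}\label{sec:setup}

Let $\Gamma:=\Sp_4(\Z)$, let $\cA_2=\Gamma\bs\bH_2$ be the moduli stack of principally polarized abelian surfaces, and let $\cA_1=\SL_2(\Z)\bs\bH$. We fix an integer $k\geq3$ and an even integer $j\geq10$, and put
\[
w:=2k+j-2,\qquad \nu:=k-2,\qquad c:=j/2+1,
\]
so that $w=2(c+\nu)$. We write $S_m$ for the space of cusp forms of weight $m$ for $\SL_2(\Z)$, and $S_{j,k}$ for the space of Siegel cusp forms of weight $\Sym^j\otimes\det^k$ for $\Gamma$. Let $f\in S_w$ and $g\in S_{j+2}$ be normalized eigenforms.

Let $p$ be a prime and fix an isomorphism $\overline\Q_p\cong\C$. Let $K/\Q_p$ be a finite extension, which we enlarge when necessary, with ring of integers $\cO$ and uniformizer $\varpi$. We denote by $\rho_f$ the Galois representation over $\cO$ on which the geometric Frobenius at $\ell$ has trace $a_\ell(f)$. Throughout the paper we assume that $p$ is large and non-Eisenstein in the following sense:
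\begin{equation}\label{eq:hyp}
p>w,\quad \bar\rho_f\text{ and }\bar\rho_g\text{ are irreducible},\quad \bar\rho_f\text{ is not a Tate twist of }\bar\rho_g.
\end{equation}
Restriction to inertia at $p$ shows that the last condition is automatic unless $p=w+j\pm1$.

Let $V$ be the representation of $\mathrm{GSp}_4$ over $\cO$ of highest weight $(k+j-3,k-3)$, regarded as a local system of weight $w-4$ on $\cA_2$. The polynomial ring $\T$ over $\cO$ in the Hecke operators $T(\ell)$, for all primes $\ell$, acts on $H^3_c(\cA_2,V)$. Consider the character
\[
\theta_{f,g}\colon\T\longrightarrow\cO,\qquad T(\ell)\longmapsto a_\ell(f)+\ell^{k-2}a_\ell(g).
\]
Let $\T'\subset\T$ be generated by the $T(\ell)$ with $\ell\nmid3p$, let $\fm\subset\T'$ be the maximal ideal determined by $\theta_{f,g}$, and set
\[
H:=H^3_c(\cA_2,V)_\fm/(\text{torsion}).
\]
The space $H\otimes K$ is the sum of a stable part, which comes from $S_{j,k}$, and an endoscopic part, in which $\theta_{f,g}$ occurs (see Theorem \ref{thm:petersen}). Let $H^{\st}$ be the intersection of $H$ with the stable part.

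Choose a $\theta_{f,g}$-eigenvector in $H/H^{\st}$ which is not divisible by $\varpi$. It lifts uniquely to an eigenvector $\Yos_{f,g}\in H\otimes K$. We define its denominator to be the ideal
\[
\Delta(\Yos_{f,g}):=\{a\in\cO\mid a\,\Yos_{f,g}\in H\}.
\]
On the analytic side, let $(\ ,\ )$ be the Petersson product and let $\eta_f\in\cO$ be the congruence number of $f$. With
$L(f\otimes g,s):=\zeta(2s-w-j)\sum_n a_n(f)a_n(g)n^{-s}$, we put
\[
\cL(f,g):=\eta_f\,\frac{L(f\otimes g,k+j)}{\pi^{w+1}(f,f)}.
\]

\begin{thm}\label{thm:main}
We have $\Delta(\Yos_{f,g})=\cL(f,g)\,\cO$.
\end{thm}

\begin{rmk}
Lemma and Ochiai \cite{LO} studied congruences for generic endoscopic representations of $\mathrm{GSp}_4$ through the discriminant of the corresponding lattice in $H^3$. Their criterion involves the adjoint $L$-value for $\mathrm{GSp}_4$ divided by a period of that lattice. In Theorem \ref{thm:main} no period of $\mathrm{GSp}_4$ appears, and $\cL(f,g)$ can be computed from finitely many Fourier coefficients.
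\end{rmk}

\subsection{Reformulation in terms of Humbert surfaces}

Let $S_f$ be the local component of $S_w(\cO)$ containing $f$, and let $H_g$ be the local component of $H^1_c(\cA_1,\Sym^j\cO^2)(-\nu)$ attached to $g$. Restriction to the locus of abelian surfaces which receive a map of degree $n$ from an elliptic curve defines a map $\Theta_n$ from $H$ to the cohomology of $\cA_1$ (see \S\ref{sec:theta}). Put $\partial:=q\,d/dq$, $G_2:=-\frac1{24}+\sum_{n\geq1}\sigma_1(n)q^n$, and
\begin{equation}\label{eq:Rg}
\cR_g:=\sum_{a+b=\nu-1}(-1)^a\binom{j+\nu}{a}\binom{\nu}{b}\,\partial^bg\cdot\partial^aG_2+\frac{\partial^\nu g}{2(j+\nu+1)}.
\end{equation}
This is a cusp form of weight $w$ (Lemma \ref{lem:rankin}). We shall deduce Theorem \ref{thm:main} from the following.

\begin{thm}\label{thm:theta}\
\begin{enumerate}
\item The series $\Theta:=\sum_{n\geq1}q^n\otimes\Theta_n$ defines an isomorphism $H/H^{\st}\xrightarrow{\sim}S_f\otimes_\cO H_g$.
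\item Let $\Theta_1^t\colon H_g\to H$ be the transpose of $\Theta_1$ under Poincar\'e duality. There is a unit $u\in\cO^\times$ such that
$\Theta\Theta_1^t(y)=u\,\cR_g'\otimes y$ for all $y$ in the $g$-eigenspace of $H_g$, where $\cR'_g$ is the component of $\cR_g$ in $S_f$.
\end{enumerate}
\end{thm}

\begin{rmk}
The series $\Theta$ is a generating series of the kind introduced by Kudla and Millson \cite{KM}. In characteristic zero, the relation between generic Yoshida lifts and the special cycle in the product of a Siegel threefold and a modular curve was studied by Sweeting \cite{Swe}. The main point of Theorem \ref{thm:theta} is the surjectivity of $\Theta$ modulo $\varpi$.
\end{rmk}

\subsection{Strategy of the proof of Theorem \ref{thm:theta}}

There are four steps.
\begin{enumerate}
\item[(I)] In \S\ref{sec:theta} we show that $\Theta$ maps $H$ to $S_f\otimes H_g$, and we describe it on a graded piece of the Hodge filtration. This piece is a coherent $H^1$.
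\item[(II)] A modular form on a Humbert surface defines a class in this $H^1$. In \S\ref{sec:residues} we compute its image under $\Theta$ by the residue theorem. The boundary terms are small compared with the coefficients of a cusp form, so it is enough to estimate them.
\item[(III)] In \S\ref{sec:test} we apply this to $g\otimes1$, which gives (2), and to products of Eisenstein series of $3$-power level. The latter give integral classes whose images are measured by products of twisted $L$-values of $f$ and $g$. This choice is modelled on Novodvorsky's integral, in the coherent form given by Loeffler, Pilloni, Skinner and Zerbes \cite{LPSZ}.
\item[(IV)] In \S\ref{sec:nonvanishing} we show that these $L$-values can be made units simultaneously. Hence $\Theta$ is surjective on one graded piece. In \S\ref{sec:proof}, Fontaine--Laffaille theory and the irreducibility of $\bar\rho_g$ then give (1).
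\end{enumerate}

\subsection{Applications to congruences of Yoshida type and to Selmer groups}

\subsubsection{The conjecture of Bergstr\"om, Faber and van der Geer}
Harder \cite{Har} conjectured that a large prime dividing $L(f,k+j)$ gives a congruence between $f$ and an eigenform in $S_{j,k}$; see \cite{ACIKY,KT} for work on this problem. Bergstr\"om, Faber and van der Geer \cite[\S10]{BFG} proposed an endoscopic counterpart, which they called a congruence of Yoshida type: a large prime dividing the algebraic part of $L(f\otimes g,k+j)$ should give an eigenform in $S_{j,k}$ congruent to $\theta_{f,g}$. We prove this for all primes satisfying \eqref{eq:hyp}.

\begin{thm}\label{thm:congruence}
The character $\theta_{f,g}\bmod\cL(f,g)$ factors through the image of $\T$ in $\mathrm{End}(S_{j,k})$. In particular, if $\varpi\mid\cL(f,g)$, then there is an eigenform $F\in S_{j,k}$ such that
\[
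\lambda_F(T(\ell))\equiv a_\ell(f)+\ell^{k-2}a_\ell(g)\pmod\varpi\quad\text{for all primes }\ell.
\]
If $F$ is unique up to scalars, then the congruence holds modulo $\cL(f,g)$.
\end{thm}

Since $\eta_f\in\cO$, the theorem applies in particular to the primes dividing $L(f\otimes g,k+j)/\pi^{w+1}(f,f)$. In \cite{BFG} ordinarity serves as a substitute for largeness. We do not need ordinarity, but we prove nothing about primes which fail \eqref{eq:hyp}.

\begin{rmk}
When $f$ and $g$ come from a definite quaternion algebra, they have a holomorphic Yoshida lift. Congruences for such lifts were obtained by B\"ocherer, Dummigan and Schulze-Pillot \cite{BDS} and by Agarwal and Klosin \cite{AK}, and their non-vanishing modulo $p$ was studied by Hsieh and Namikawa \cite{HN}; see also \cite{HP} for families. These works do not apply in level one, where there is no holomorphic Yoshida lift.
\end{rmk}

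\subsubsection{Selmer groups}
Put $\rho_{f,g}:=\rho_f\otimes\rho_g(k+j-1)$. The Bloch--Kato conjecture \cite{BK} predicts equality in the following statement.

\begin{thm}\label{thm:selmer}
The Bloch--Kato Selmer group of $\rho_{f,g}$ satisfies
\[
\operatorname{length}_\cO H^1_{\mathrm f}(\Q,\rho_{f,g}\otimes K/\cO)\ \geq\ \operatorname{ord}_\varpi\cL(f,g).
\]
\end{thm}

The passage from congruences to Selmer groups is Ribet's method, as in \cite{AK,BDS}. For bounds in the opposite direction in the ordinary case, see \cite{KLZ}.

\section{Preliminaries}

We write $e(x):=e^{2\pi ix}$, and $A\sim B$ if $A$ and $B$ differ by a $p$-adic unit. All stabilizers on $\cA_1$ and $\cA_2$ have order prime to $p$. Integrals and residues on quotients are taken in the orbifold sense.

\subsection{Elliptic modular forms}\label{sec:elliptic}

Let $h\in\{f,g\}$ have weight $d+2$. Let $\T_h$ and $S_h$ be the local components at $h$ of the Hecke algebra and of $S_{d+2}(\cO)$. By the definition of the congruence number $\eta_h$, the functional
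\[
\lambda_h(\phi):=\eta_h\,(\phi,h)/(h,h)
\]
maps $S_{d+2}(\cO)$ onto $\cO$.

Let $\cM_d$ be the module of homogeneous polynomials of degree $d$ in $X,Y$, with the action $(\gamma P)(v)=P(\gamma^{-1}v)$. Matrices act on modular symbols by $(\Phi|\gamma)\{x,x'\}(P)=\Phi\{\gamma x,\gamma x'\}(\gamma P)$. We decompose the symbol $\int_x^{x'}h(z)P(z,1)\,dz$ as $\Omega_h^+\Phi_h^++\Omega_h^-\Phi_h^-$, where $\Phi_h^\pm$ is $\cO$-valued, is nonzero modulo $\varpi$, and has sign $\pm$ under $\diag(-1,1)$. For a Dirichlet character $\chi$ and $1\leq s\leq d+1$ we put
\[
L^{\rm alg}(h,\chi,s):=\frac{L(h,\chi,s)}{\pi^s\,\Omega_h^\epsilon},\qquad\epsilon=(-1)^{s-1}\chi(-1).
\]

\begin{prop}\label{prop:elliptic}\
\begin{enumerate}
\item A form in $S_{d+2}$ lies in $S_{d+2}(\cO)$ if its coefficients $a_n$ with $n<p$ lie in $\cO$. The algebra $\T_h$ is generated by the $T_\ell$ with $\ell\nmid3p$.
\item The module $S_h$ is free of rank one over $\T_h$, and $(h,h)\sim\eta_h\Omega_h^+\Omega_h^-$.
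\item For a finite extension $\F$ of $\cO/\varpi$, the degeneracy map
\[
H^1(\SL_2(\Z),\cM_d(\F)^\vee)^{\oplus2}\longrightarrow H^1(\Gamma_0(3),\cM_d(\F)^\vee)
\]
is injective on the local component at $h$.
\end{enumerate}
\end{prop}

Claim (1) follows from the integral echelon basis of $S_{d+2}$, the duality between forms and Hecke operators, and the Chebotarev theorem. Claim (2) follows from the multiplicity one theorem of Faltings and Jordan \cite{FJ} and Hida's formula \cite{Hid}; see also \cite{DFG}. Claim (3) is Ihara's lemma in weight less than $p$ \cite{Dia}.

\begin{lem}\label{lem:growth}
Let $\phi\in S_w$ and $\psi\in S_{j+2}$. If $a_n(\phi)=n^\nu a_n(\psi)+O(n^{w/2-1})$ for primes $n$, then $\phi=0$.
\end{lem}

\begin{proof}
Dividing by $n^{(w-1)/2}$, we obtain a linear combination of the unitarily normalized eigenvalues $\tilde a_n(h_i)$ of distinct eigenforms which tends to zero. By Rankin--Selberg theory,
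\[
\sum_{n\text{ prime}}\tilde a_n(h_i)\tilde a_n(h_{i'})n^{-s}=\delta_{ii'}\log\tfrac1{s-1}+O(1)\qquad(s\to1^+).
\]
Hence all coefficients of the combination vanish.
\end{proof}

\subsection{The cohomology of $\cA_2$}

The representation $V$ is irreducible modulo $\varpi$, and so carries a perfect $\Sp_4$-invariant pairing. On differential forms, the Hecke operators are
\begin{equation}\label{eq:hecke}
T(\ell)\xi=\ell^{w/2-2}\sum_{\delta}\xi|(\delta/\sqrt\ell),
\end{equation}
where $\delta$ runs over the integral similitudes of multiplier $\ell$ modulo $\Gamma$ on the left. They are self-adjoint for Poincar\'e duality.

\begin{thm}[{\cite[Theorem 2.1 and \S4]{Pet}, \cite[Theorem 1.1]{Wei}}]\label{thm:petersen}
The inner cohomology $H^3_!(\cA_2,V\otimes K)$ is a direct sum of Hecke eigenspaces of the following two kinds.
\begin{enumerate}
\item For each $F$ in an eigenbasis of $S_{j,k}$, a stable summand with the eigenvalues of $F$. It carries an irreducible four-dimensional Galois representation $\rho_F$ with Frobenius traces $\lambda_F(T(\ell))$.
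\item For each pair of normalized eigenforms $(f',g')\in S_w\times S_{j+2}$, an endoscopic summand with eigenvalues $\theta_{f',g'}$. It is isomorphic to $\rho_{g'}(-\nu)\otimes K$.
\end{enumerate}
\end{thm}

The representations $\bar\rho_{f'}$ and $\bar\rho_{g'}(-\nu)$ have the distinct Fontaine--Laffaille weights $\{0,w-1\}$ and $\{\nu,k+j-1\}$. Hence $(f',g')$ contributes to $H$ if and only if $f'\in S_f$ and $g'\in S_g$. In particular,
\begin{equation}\label{eq:rank}
\operatorname{rank}H/H^{\st}=\operatorname{rank}S_f\otimes H_g.
\end{equation}

\begin{lem}\label{lem:boundary}
The map $H^3_c(\cA_2,V)_\fm\to H^3(\cA_2,V)_\fm$ is an isomorphism. Consequently Poincar\'e duality is perfect on $H$.
\end{lem}

\begin{proof}
We use the standard d\'evissage of the Borel--Serre boundary (cf.\ \cite[\S3]{NT}). It shows that a mod $\varpi$ eigensystem in the boundary cohomology comes, through the Satake map, from the mod $p$ cohomology of a proper Levi subgroup at $p$-power level. These Levi subgroups are products of copies of $\GL_1$ and $\GL_2$. The eigenvalues of the $T(\ell)$ are therefore the Frobenius traces of $\bar\sigma\oplus\overline\F_p(a)\oplus\overline\F_p(b)$ or of $\bar\sigma\oplus\bar\sigma(a)$, with $\dim\bar\sigma=2$. By \eqref{eq:hyp} and the Brauer--Nesbitt theorem, these are not the traces of $\bar\rho_f\oplus\bar\rho_g(-\nu)$. Thus the boundary cohomology vanishes at $\fm$.
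\end{proof}

\subsection{The Hodge filtration}

Let $\bA$ be a smooth toroidal compactification over $\cO$, with boundary $D$ and Hodge bundle $\mathbb E$. Put
\[
\cW:=\Sym^{w-2}\mathbb E\otimes(\det\mathbb E)^{2-\nu},\qquad \cW':=\cW^\vee\otimes(\det\mathbb E)^3.
\]
We write $Z=\sm{\tau_1}{z}{z}{\tau_2}$ for the variable on $\bH_2$. A section of $\cW$ is a function $F(Z;X,Y)$ with values in $\cM_{w-2}(\C)$. If $J$ is the usual automorphy factor of $\gamma\in\Sp_4(\R)$ at $Z$, then
\[
(F|\gamma)(Z;X,Y)=(\det J)^{\nu-2}F\bigl(\gamma Z;(X,Y)J^{-1}\bigr).
\]

Let $\Lambda$ be a subquotient of a lattice in a crystalline representation with Hodge numbers in $[0,p-2]$. We denote by $\gr\Lambda$ the graded piece of degree $k+j-1$ of its Fontaine--Laffaille module. The functor $\gr$ is exact \cite{FL}. Let $\fu$ be the Lie algebra of the unipotent radical of the Siegel parabolic. As $w-1\leq p-2$, we can use Faltings' comparison theorem and the integral BGG complex.

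\begin{thm}[{\cite[Theorems 4.1, 5.3 and 6.2]{Fal}, \cite[\S\S5--6]{MT}}]\label{thm:faltings}
The Fontaine--Laffaille modules of $H^3(\cA_2,V)$ and $H^3_c(\cA_2,V)$ are the corresponding logarithmic de Rham cohomology groups of $\bA$, and the Hodge spectral sequences degenerate. The graded pieces of degrees $\nu$ and $k+j-1$ of the de Rham complex are quasi-isomorphic to $\cW'[-1]$ and $\cW[-2]$, these bundles being attached to $H^1(\fu,V)$ and $H^2(\fu,V)$. In particular,
\[
\gr H^3(\cA_2,V)=H^1(\bA,\cW),\qquad \gr H^3_c(\cA_2,V)=H^1(\bA,\cW(-D)).
\]
\end{thm}

In the same way $\gr H_g=S_g$ \cite{FJ}. After inverting $p$, the comparison isomorphisms commute with pull-backs, cup products and traces, and therefore with all the correspondences below. We only use this rational functoriality.

\section{Construction of the map $\Theta$}\label{sec:theta}

\subsection{Definition of $\Theta_n$}

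For a real $4\times2$ matrix $v$ with rows $x_1,x_2,y_1,y_2$, we write $v=(v_1,v_2)$, where $v_i$ is the square matrix with rows $x_i,y_i$. The symplectic product of the two columns of $v$ is
\[
Q(v):=\det v_1+\det v_2.
\]
Let $L_n$ be the set of integral $v$ with $Q(v)=n$. We embed $\SL_2\times\SL_2$ in $\Sp_4$ by its action on $(v_1,v_2)$. It preserves the divisor $\cD:=\{z=0\}=\bH\times\bH$.

If $Q(v)>0$, choose $\gamma_v\in\Sp_4(\R)$ with $v=Q(v)^{1/2}\gamma_v(1,0)$. For $\tau\in\bH$ we obtain a curve
\[
C_v(\tau):=\gamma_v\{\diag(\tau,\tau')\mid\tau'\in\bH\}=\Bigl\{Z\ \Big|\ v\tbinom\tau1\in\tbinom Z1\C^2\Bigr\},
\]
on which the stabilizer $\Gamma_v$ of $v$ acts.

The restriction of $V$ to $\SL_2\times\SL_2$ is a direct sum of modules $\Sym^a\boxtimes\Sym^b$ with $a,b<p-1$. By the branching law, $\Sym^j\boxtimes1$ occurs exactly once. Let $\br$ be the projection onto it. For a closed compactly supported $V$-valued $3$-form $\xi$ on $\cA_2$, we put
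\[
\mu(v,\xi):=Q(v)^{w/2-2}\,\br\bigl((\xi|\gamma_v)|_\cD\bigr),\qquad
\Theta_n(\xi):=\sum_{v\in\Gamma\bs L_n}\int_{\Gamma_v\bs C_v(\tau)}\mu(v,\xi).
\]
For $\gamma\in\Sp_4(\R)$, $t>0$ and $\beta\in\SL_2(\R)$, we have, with the evident identifications of curves,
\begin{equation}\label{eq:formal}
\mu(v,\xi|\gamma)=\mu(\gamma v,\xi),\qquad\mu(tv,\xi)=t^{w-4}\mu(v,\xi),\qquad\mu(v\beta,\xi)=\mu(v,\xi)|\beta,
\end{equation}
where $\beta$ acts on the variable $\tau$.

The union of the curves $\Gamma_v\bs C_v(\tau)$ is a fibre, over $\cA_1$, of the moduli stack of homomorphisms $E\to A$ which pull the polarization back to one of degree $n$. This stack is finite over $\cA_2$. Since $v\in L_n$ splits $\Z[1/n]^4$ orthogonally, the map of local systems in $\mu$ is defined over $\cO[1/n]$: up to an integral power of $n$, it is $\br$ followed by pull-back to $E$. Hence
\[
\Theta_n\colon H^3_c(\cA_2,V\otimes K)\longrightarrow H^1_c(\cA_1,\Sym^jK^2)(-\nu)
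\]
is Galois equivariant, and it is integral if $p\nmid n$.

\subsection{Hecke operators}

Let $T_\ell$ act on formal $q$-series by the usual formula in weight $w$, and put
\[
\theta(T(\ell)):=T_\ell\otimes1+\ell^\nu\,1\otimes T_\ell.
\]

\begin{lem}\label{lem:hecke}
We have $\Theta\circ T=\theta(T)\circ\Theta$ for all $T\in\T$.
\end{lem}

\begin{proof}
By \eqref{eq:hecke} and \eqref{eq:formal}, $\Theta_n(T(\ell)\xi)$ is obtained from the sum defining $\Theta_{n\ell}(\xi)$ by counting each $v$ as many times as there are Lagrangian planes in $\F_\ell^4$ containing the image of $v\bmod\ell$. According as this image has dimension $2$, $1$ or $0$, the number is $1$, $1+\ell$ or $(1+\ell)(1+\ell^2)$. In all cases it equals
\[
1+\ell\cdot\#\{\text{lines in }\ker(v\bmod\ell)\}+\ell^3\cdot\mathbf 1_{v\equiv0\ (\ell)}.
\]
Lines in the kernel correspond to factorizations $v=v'\beta$, where $v'\in L_n$ and $\beta$ runs over the integral matrices of determinant $\ell$ modulo $\SL_2(\Z)$. In weight $j+2$ we have $T_\ell\phi=\ell^{j/2}\sum_\beta\phi|(\beta/\sqrt\ell)$, and $w/2-2-j/2=\nu-1$. So \eqref{eq:formal} gives
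\[
\Theta_n(T(\ell)\xi)=\Theta_{n\ell}(\xi)+\ell^\nu T_\ell\Theta_n(\xi)+\ell^{w-1}\Theta_{n/\ell}(\xi).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:image}
The map $\Theta$ kills $H^{\st}$, and $\Theta(H)$ is a $\T_f\otimes\T_g$-submodule of $S_f\otimes H_g$. On the summand attached to $(f',g')$ we have $\Theta=f'\otimes\Theta_1$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:petersen} and Galois equivariance, $\Theta_n$ kills the stable summands and maps the summand of $(f',g')$ to the $g'$-eigenspace. On that summand Lemma \ref{lem:hecke} reads $a_\ell(f')\Theta_n=\Theta_{n\ell}+\ell^{w-1}\Theta_{n/\ell}$, so $\Theta_n=a_n(f')\Theta_1$. Since $\Theta_n$ is integral for $n<p$, Proposition \ref{prop:elliptic}(1) gives $\Theta(H)\subset S_f\otimes H_g$.

The image is Galois stable, so it is stable under $1\otimes T_\ell$ for $\ell\neq p$ by the Eichler--Shimura relation. By Lemma \ref{lem:hecke} it is then stable under $T_\ell\otimes1$ as well. These operators generate $\T_f\otimes\T_g$.
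\end{proof}

\subsection{The map $\Theta$ in coherent cohomology}

On $\cD$ we have $\mathbb E=\omega_1\oplus\omega_2$, and the monomial $X^aY^b$ spans a summand $\omega_1^{a+2-\nu}\omega_2^{b+2-\nu}$ of $\cW$.

\begin{lem}\label{lem:koszul}
Restriction to $\cD$ followed by $\br$ induces, on the graded de Rham complexes, unit multiples of the projections
\[
\cW|_\cD\longrightarrow\omega_1^{j+2}\omega_2^2\qquad\text{and}\qquad\cW'|_\cD\longrightarrow\omega_1^{-j}\omega_2^2.
\]
\end{lem}

\begin{proof}
Write $\fu=\fu_0\oplus\cO E$, where $\fu_0=\fn\times\fn$ is the nilradical of the Borel subalgebra of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ and $E$ has weight $(1,1)$. The graded de Rham complexes are Koszul complexes, so the two maps are attached to
\[
H^i(\fu,V)\longrightarrow H^i(\fu_0,V)\longrightarrow H^{i-1}(\fn,\Sym^j)\otimes H^1(\fn,1)\qquad(i=2,1).
\]
These commute with the torus, whose weights in $H^i(\fu,V)$ have multiplicity one. It therefore suffices to prove that they are surjective.

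The target is a direct summand of $H^i(\fu_0,V)$ on which the second factor of the torus has weight $-2$. The image of $H^i(\fu,V)$ in $H^i(\fu_0,V)$ is the kernel of $E$. For $0\leq b<p-1$ the weights of $H^\bullet(\fn,\Sym^b)$ are $b$ and $-b-2$, so the weight $-1$ does not occur in $H^i(\fu_0,V)$. Hence $E$ kills the summand in question.
\end{proof}

We write $\cf F$ for the coefficient of $X^{j+\nu}Y^\nu$ in $F$. For fixed $\tau$, a local section $F$ of $\cW$ gives a $1$-form on $C_v(\tau)$,
\[
r_v(F):=Q(v)^{w/2-2}\,\cf(F|\gamma_v)\bigl(\diag(\tau,\tau')\bigr)\,2\pi i\,d\tau'.
\]
A class $\xi\in H^1(\bA,\cW(-D))$ thus gives a class $r_v(\xi)$ in $H^1(\Omega^1)$ of the compactification of $\Gamma_v\bs C_v(\tau)$. By Lemma \ref{lem:koszul}, after rescaling $\br$ by a unit, the map induced by $\Theta_n$ on $\gr$ is
\begin{equation}\label{eq:coherent}
\Theta_n(\xi)(\tau)=\sum_{v\in\Gamma\bs L_n}\operatorname{tr}r_v(\xi),\qquad\Theta_n(\xi)\in S_{j+2}.
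\end{equation}

\section{Residues}\label{sec:residues}

\subsection{Polar parts along Humbert surfaces}

Let $(c_1,c_2)$ be $(c,c)$ or $(j+2,0)$. For a holomorphic function $\sigma$ on $\cD$, consider the principal part
\[
[\sigma]:=\frac{\sigma(\tau_1,\tau_2)}{2\pi iz}\,X^{c_1+\nu-1}Y^{c_2+\nu-1}.
\]
For $\beta\in\SL_2(\R)^2$ we have $[\sigma]|\beta=[\sigma|\beta]$ modulo holomorphic sections, where $\beta$ acts on $\sigma$ in weight $(c_1,c_2)$.

\begin{dfn}
Let $\gamma_0\in\Sp_4(\R)$ be proportional to a rational matrix. Let $\Gamma'\subset\SL_2(\Q)^2\cap\gamma_0\Gamma\gamma_0^{-1}$ be a congruence subgroup, and let $\sigma$ be a modular form of weight $(c_1,c_2)$ for $\Gamma'$. If $c_2=0$, we require $\sigma$ to be a cusp form in $\tau_1$. We put
\[
\cP(\sigma,\gamma_0):=\sum_{\gamma\in\Gamma'\bs\gamma_0\Gamma}[\sigma]|\gamma.
\]
A \emph{polar part of type $(c_1,c_2)$} is a finite linear combination of such locally finite sums. The Hecke operators act on polar parts by \eqref{eq:hecke}.
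\end{dfn}

The map $\gamma_0^{-1}\colon\Gamma'\bs\cD\to\cA_2$ extends to a suitable toroidal compactification $\overline S$ of its source. Pull-back and the Kodaira--Spencer isomorphisms give a map
\[
H^2(\bA,\cW'(-D))\longrightarrow H^2(\overline S,\omega_1^{-c_1}\omega_2^{-c_2}\otimes\Omega^2).
\]
Its Serre dual sends $\sigma$ to a class $\cl\cP(\sigma,\gamma_0)\in H^1(\bA,\cW)\otimes\C$; cf.\ \cite{LPSZ}. We use three properties of this push-forward.

First, it factors through cohomology with supports in the image of $\overline S$. So on the open part of $\bA$ where the toric rank is at most one, $\cl\cP$ is the obstruction to finding a meromorphic section with principal part $\cP$. Second, $\cl$ commutes with the Hecke operators. Third, let $\gamma_0\in\Sp_4(\Z[1/3])$ and $\Gamma'=\Gamma(N)^2$ with $N$ a power of $3$. Then the map is given by an isogeny of $3$-power degree from a product of elliptic curves. It extends to the compactifications over $\cO$ and identifies the Hodge bundles \cite[IV.5]{FC}. Hence $\cl\cP(\sigma,\gamma_0)$ is integral if $\sigma$ has its $q$-expansion in $\cO$.

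\subsection{Residues in the interior}

A divisor $\gamma^{-1}\cD$ contains $C_v(\tau)$ if and only if one of the two components of $\gamma v$ is zero. We say that $\cP$ is \emph{transversal to $v$} if this happens for none of its divisors.

We define $\Res_n(\cP)(\tau)$ as the sum, over $v\in\Gamma\bs L_n$, of the residues of $r_v(\cP)$ on $\Gamma_v\bs C_v(\tau)$, where the terms of $\cP$ whose divisor contains $C_v(\tau)$ are omitted. Put $\Res(\cP):=\sum_nq^n\otimes\Res_n(\cP)$. The residues satisfy \eqref{eq:formal}, which is all that was used in Lemma \ref{lem:hecke}. Therefore
\begin{equation}\label{eq:reshecke}
\Res(T\cP)=\theta(T)\Res(\cP)\qquad(T\in\T).
\end{equation}

For a form $\phi$ of weight $m$ and a matrix $\beta$ of positive determinant, we write $(\phi\|\beta)(\tau):=(\det\beta)^{m-1}J(\beta,\tau)^{-m}\phi(\beta\tau)$, and similarly in two variables. We also need the Rankin--Cohen polynomial
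\[
P(n_1,n_2):=\sum_{a+b=\nu}(-1)^a\binom{c_1+\nu-1}{a}\binom{c_2+\nu-1}{b}n_1^bn_2^a.
\]

\begin{lem}\label{lem:interior}
We have
\[
\Res_n(\cP(\sigma,\gamma_0))(\tau)=-\sum_{\substack{v\in\Gamma'\bs\gamma_0L_n\\ \det v_1,\ \det v_2>0}}P(\det v_1,\det v_2)\,\bigl(\sigma\|(v_1,v_2)\bigr)(\tau,\tau).
\]
This is a modular form of level one and weight $j+2$, and it is cuspidal if $c_2=0$.
\end{lem}

\begin{proof}
By unfolding, we have to sum the residues of $r_v([\sigma])$ over $v\in\Gamma'\bs\gamma_0L_n$ with $v_1,v_2\neq0$. A point of $C_v(\tau)\cap\cD$ must be $\diag(v_1\tau,v_2\tau)$, so there is one exactly when both $n_i:=\det v_i$ are positive.

In that case put $\beta_i:=v_i/\sqrt{n_i}$, $s_i:=\sqrt{n_i/n}$ and $A:=\sm{s_1}{-s_2}{s_2}{s_1}$. We may take $\gamma_v=(\beta_1,\beta_2)\diag(A,A)$. The off-diagonal entry of $A\diag(\tau,\tau')\,{}^tA$ is $s_1s_2(\tau-\tau')$. Hence the residue is
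\[
-\frac{n^{w/2-2}}{s_1s_2}\,\bigl(\sigma|(\beta_1,\beta_2)\bigr)(\tau,\tau)\ \cf\Bigl((s_1X-s_2Y)^{c_1+\nu-1}(s_2X+s_1Y)^{c_2+\nu-1}\Bigr).
\]
The last factor equals $s_1^{c_1-1}s_2^{c_2-1}n^{-\nu}P(n_1,n_2)$. Since $c_1+c_2+2\nu=w$, the powers of $n$ cancel and we obtain the formula. The sum is finite, and the last assertion follows.
\end{proof}

\subsection{Residues at the cusps}

\begin{prop}\label{prop:cusps}
Let $\cP$ be a polar part, and suppose that $\xi\in H^1(\bA,\cW(-D))\otimes\C$ maps to $\cl\cP$. Fix $\tau$, and let $n$ tend to infinity through primes.
\begin{enumerate}
\item If $\cP$ has type $(c,c)$ and is transversal to every integral $v$ with $3\nmid Q(v)$, then
\[
\Theta_n(\xi)=\Res_n(\cP)+O(n^{w/2-1}).
\]
\item If $\cP$ has type $(j+2,0)$, then there is $\psi\in S_{j+2}$ such that
\[
\Theta_n(\xi)=\Res_n(\cP)+n^\nu T_n\psi+O(n^{w/2-1}).
\]
\end{enumerate}
\end{prop}

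\begin{proof}
The compactified curves lie in the part of $\bA$ where the toric rank is at most one. There we can represent $\xi$ by the differences $F_i-F_{i'}$ of local meromorphic sections $F_i$ of $\cW$ with principal part $\cP$. The differences vanish along $D$, so the $F_i|_D$ glue. Near $\tau_2=i\infty$ they give a meromorphic function $\phi(\tau_1,z;X,Y)$, invariant under the Jacobi group $\SL_2(\Z)\ltimes\Z^2$. Here an element $[a,b]$ of the Heisenberg group acts by
\[
(\phi|[a,b])(\tau_1,z;X,Y)=\phi(\tau_1,z+a\tau_1+b;X,Y+aX).
\]

A divisor $\gamma^{-1}\cD$ meets this boundary component only if $\gamma\in\SL_2(\R)^2\,[a,b]$ for some $(a,b)$, up to the interchange of $\tau_1$ and $\tau_2$. Taking constant terms in $\tau_2$, we see that the principal parts of $\phi$ are
\begin{equation}\label{eq:poles}
[\sigma_{a,b}(\tau_1)]\,\big|\,[a,b],\qquad(a,b)\in N^{-1}\Z^2,
\end{equation}
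for some $N$. Here $\sigma_{a,b}$ is a modular form of weight $c_1$ depending only on $(a,b)$ modulo $\Z^2$. In type $(j+2,0)$ the interchanged terms contribute nothing and $\sigma_{a,b}$ is cuspidal.

We shall use the following observation. Let $\sum_{i\leq m}\phi_iX^{w-2-i}Y^i$ be meromorphic in $z$ and invariant under $\Z^2$, with $m\geq1$ and $\phi_m$ holomorphic. Then $\phi_m$ is elliptic, hence constant, and $\phi_{m-1}(z)-\phi_{m-1}(z+\tau_1)=m\phi_m$. Integration around a period parallelogram gives
\begin{equation}\label{eq:top}
m\phi_m=2\pi i\sum\operatorname{res}\phi_{m-1}.
\end{equation}

If $\cP$ is transversal to $v$, the residue theorem expresses $\operatorname{tr}r_v(\xi)$ as the sum of the interior residues and the residues at the cusps. Move each cusp to $\tau_2=i\infty$ by an element of $\Gamma$. Then $v$ has last row zero, and the orbits of such $v$ under the Jacobi group are represented by
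\[
v=[a,b](v_1,0),\qquad v_1\in\SL_2(\Z)\bs\{\beta\in M_2(\Z)\mid\det\beta=n\},\quad(a,b)\in\Z^2v_1^{-1}/\Z^2.
\]
The stabilizer of the cusp in $\Gamma$ also contains $-1$. Thus the pair $(v_1,(a,b))$ contributes
\begin{equation}\label{eq:cuspterm}
\tfrac12\,n^{w/2-2}\,\cf\bigl(\phi|[a,b]|\beta_1\bigr)(\tau,0),\qquad\beta_1:=v_1/\sqrt n.
\end{equation}
By transversality, the function in \eqref{eq:cuspterm} has no pole at $z=0$.

(1) Fix $v_1$, let $\Phi:=\sum_{(a,b)}\phi|[a,b]|\beta_1$, and put
\[
\Psi(z;X,Y):=\Phi(\tau,n^{-1/2}z;X,n^{-1/2}Y).
\]
The function $\Phi$ is invariant under $n^{-1/2}\Z^2$, so $\Psi$ is invariant under $\Z^2$. Its principal parts have the shape \eqref{eq:poles} with the same $N$, and their coefficients are $O(n^{1-w/4}B(v_1))$, where $B(v_1):=\max_{a,b}|(\sigma_{a,b}|\beta_1)(\tau)|$.

By \eqref{eq:top}, an entire invariant function is a multiple of $X^{w-2}$, and so is killed by $\cf$ because $\nu\geq1$. Hence $\cf\Psi(0)$ is given by a linear form, independent of $n$, in the finitely many coefficients of the principal parts. It follows that
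\[
\cf\Phi(\tau,0)=n^{\nu/2}\cf\Psi(0)=O\bigl(n^{1-c/2}B(v_1)\bigr).
\]
Let $E(\tau,s)=\sum\operatorname{Im}(\gamma\tau)^s$ be the real analytic Eisenstein series of level one. For any modular form $\sigma'$ of weight $c$, the function $\operatorname{Im}(\tau_1)^{c/2}|\sigma'(\tau_1)|$ is $O(E(\tau_1,c/2))$ on $\bH$. Therefore
\[
\sum_{v_1}B(v_1)\ll\sum_{v_1}E(v_1\tau,c/2)=(n^{c/2}+n^{1-c/2})E(\tau,c/2).
\]
So the sum of all the terms \eqref{eq:cuspterm} is $O(n^{w/2-1})$.

(2) The $v\in L_n$ of rank one modulo $n$ are the products $v'\beta$ with $v'\in L_1$ and $\det\beta=n$. By \eqref{eq:formal}, they contribute $n^{\nu-1}T_n(\Theta_1(\xi)-\Res_1(\cP))$ to $\Theta_n(\xi)-\Res_n(\cP)$. This is $O(n^{w/2-1})$, because $T_n$ is applied to a fixed cusp form.

Each of the other $v\in L_n$ spans a primitive sublattice on which the symplectic form has divisor $n$. The planes attached to the divisors of $\cP$ form finitely many $\Gamma$-orbits, so $\cP$ is transversal to these $v$ when $n$ is large. Their cusps correspond to the $n-1$ nonzero classes $(a,b)$ for each $v_1$. The principal parts \eqref{eq:poles} have degree $\nu-1$ in $Y$. By \eqref{eq:top}, $\phi$ has degree at most $\nu$ in $Y$, and $\cf\phi=\nu^{-1}\sum\sigma_{a,b}$. This is a cusp form of level one, and it does not change when $\phi$ is replaced by $\phi|[a,b]$. The terms \eqref{eq:cuspterm} therefore add up to $\frac12(n-1)n^{\nu-1}T_n\cf\phi$, and we can take $\psi=\frac12\cf\phi$.
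\end{proof}

\section{Two explicit polar parts}\label{sec:test}

Choose $T_\fm\in\T'$ which acts as the projector onto the $\fm$-component on $H^3_c(\cA_2,V)$, on $H^3(\cA_2,V)$ and, through $\theta$, on $S_w(\cO)\otimes S_{j+2}(\cO)$. Thus $\theta(T_\fm)$ is the projector onto $S_f\otimes S_g$. By Lemma \ref{lem:boundary} and Theorem \ref{thm:faltings}, each polar part $\cP$ gives an element
\[
\xi(\cP):=\cl(T_\fm\cP)\in\gr H\otimes\C,
\]
which lies in $\gr H$ if $\cl\cP$ is integral.

\subsection{The polar part attached to $g$}

Let $\cP_g:=\cP(g\otimes1,1)$, with $\Gamma'=\SL_2(\Z)^2$.

\begin{lem}\label{lem:rankin}
We have $\cR_g\in S_w(\cO)$ and $\lambda_f(\cR_g)\sim\cL(f,g)$.
\end{lem}

\begin{proof}
This is the computation of Rankin and Shimura \cite{Shi}. Let $G_2^*:=G_2+(8\pi y)^{-1}$, and let $\delta$ be the Maass--Shimura operator. Holomorphic projection in weight $w$ sends $(4\pi y)^{-i}q^n$ to $\frac{(w-2-i)!}{(w-2)!}n^iq^n$. Applied to $g\,\delta^{\nu-1}G_2^*$, it gives $(-1)^{\nu-1}\binom{w-2}{\nu-1}^{-1}\cR_g$: the term $G_2$ yields the Rankin--Cohen bracket in \eqref{eq:Rg}, and $(8\pi y)^{-1}$ yields the last term. Unfolding gives
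\[
(g\,\delta^{\nu-1}G_2^*,f)=\pm\frac{\nu!\,(k+j-1)!}{24\,(4\pi)^{w-1}}\cdot\frac{L(f\otimes g,k+j)}{\zeta(2)}.
\]
All the rational constants are units, since $p>w$.
\end{proof}

\begin{prop}\label{prop:g}
We have $\Theta(\xi(\cP_g))\sim\cR_g'\otimes g$.
\end{prop}

\begin{proof}
Lemma \ref{lem:interior} gives
\[
\Res_n(\cP_g)=-\sum_{n_1+n_2=n,\ n_i>0}P(n_1,n_2)\,a_{n_1}(g)\,\frac{\sigma_1(n_2)}{n_2}\cdot g.
\]
For $a+b=\nu-1$ we have $\binom{j+\nu+1}{a+1}\binom{\nu-1}{b}=u\binom{j+\nu}{a}\binom\nu b$, with the unit $u=(j+\nu+1)/\nu$. Hence
\[
\Res(\cP_g)=u\Bigl(\cR_g-\frac{\partial^\nu g}{2(j+\nu+1)}+\frac\nu{24}\,\partial^{\nu-1}g\Bigr)\otimes g.
\]
The series $\partial^\nu g$ is an eigenvector for the Hecke operators of weight $w$, and the coefficients of $\partial^{\nu-1}g$ are $O(n^{w/2-1})$. Now apply \eqref{eq:reshecke} and Proposition \ref{prop:cusps}(2) to $T_\fm\cP_g$. For primes $n$, the $n$-th coefficient of
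\[
\Theta(\xi(\cP_g))-u\,\cR_g'\otimes g\in S_w\otimes S_{j+2}
\]
is then of the form $n^\nu T_n\psi+O(n^{w/2-1})$ with $\psi\in S_{j+2}$. We evaluate at any $\tau$ and conclude by Lemma \ref{lem:growth}.
\end{proof}

\subsection{Polar parts attached to Eisenstein series}

Let $M\geq9$ be a power of $3$, and let $\chi_1,\chi_2$ be primitive characters modulo $M$ with
\begin{equation}\label{eq:parity}
\chi_1\chi_2(-1)=(-1)^c.
\end{equation}
For $0<a,b<M$ prime to $3$, put
\[
\gamma_{a,b}:=\begin{pmatrix}1&S_a\\0&1\end{pmatrix}\begin{pmatrix}{}^tD_b^{-1}&0\\0&D_b\end{pmatrix},\qquad
S_a:=\frac a{M^3}\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad D_b:=\begin{pmatrix}1&0\\b&M\end{pmatrix}.
\]
Let $N$ be a power of $3$ such that $\Gamma':=\Gamma(N)^2$ lies in every $\gamma_{a,b}\Gamma\gamma_{a,b}^{-1}$. For a row vector $u=(u',u'')$ we write $u(\tau):=u'\tau+u''$, and $\wedge$ denotes the determinant of two rows. We define
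\[
G(\tau):=(2\pi i)^{-c}\sum_{u\equiv(0,1)\ (N)}u(\tau)^{-c},\qquad
\cP_\chi:=\sum_{a,b}\bar\chi_2(a)\bar\chi_1(b)\,\cP(G\otimes G,\gamma_{a,b}).
\]
Note that $c\geq6$. The $q$-expansion of $G$ is $p$-integral because $p>c+1$. Hence $\xi(\cP_\chi)\in\gr H$.

The lattice $\gamma_{a,b}\Z_3^4$ is not the sum of its intersections with the two planes preserved by $\SL_2\times\SL_2$, since $D_b\Z_3^2$ is not a product of two lattices. An integral $v$ with $3\nmid Q(v)$ and with $\gamma_{a,b}v$ in one of these planes would give such a splitting. So $\cP_\chi$ satisfies the hypothesis of Proposition \ref{prop:cusps}(1). The same holds for $T_\fm\cP_\chi$, as $T_\fm$ involves no operator at $3$.

Let $U:=\Z^2\smallsetminus3\Z^2$. For $u_1,u_2\in U$ we put
\[
\kappa(u_1,u_2):=\bar\chi_1(b)\,\chi_2\Bigl(\frac{u_1\wedge u_2}M\Bigr)\quad\text{if }u_2\equiv bu_1\pmod M,
\]
and $\kappa(u_1,u_2):=0$ if there is no such $b$. For $m\geq0$ we define
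\[
B_m(\tau):=(2\pi i)^{-2c-m}\sum_{u_1,u_2\in U}\frac{\kappa(u_1,u_2)\,(u_1\wedge u_2)^m}{\bigl(u_1(\tau)u_2(\tau)\bigr)^{c+m}}.
\]
Since $|u_1\wedge u_2|\operatorname{Im}\tau\leq|u_1(\tau)u_2(\tau)|$, the sum of absolute values converges and has moderate growth. The function $\kappa$ is $\SL_2(\Z)$-invariant and vanishes when $u_1\wedge u_2=0$. Hence $B_m\in S_{2c+2m}$.

Let $e_3$ be the character of $\Q_3/\Z_3$ which agrees with $e$ on $\Z[1/3]$. For a Schwartz function $\varphi$ on $M_2(\Q_3)$, put
\[
\hat\varphi\tbinom y{y'}:=\int_{\Q_3^2}\varphi\tbinom xy\,e_3(-x\wedge y')\,dx.
\]

\begin{lem}\label{lem:poisson}
If $\varphi$ is left $\Gamma(N)$-invariant, then for $t,\tau\in\bH$ we have
\[
\sum_{\substack{v\in\Gamma(N)\bs M_2(\Z[1/3])\\ \det v>0}}\varphi(v)\,(G\|v)(\tau)\,e(t\det v)\ \sim\ (2\pi i)^{-2c}\sum_{u,s}\frac{\hat\varphi({}^tu\,s)}{u(t)^c\,s(\tau)^c},
\]
with a unit depending only on $N$ and $c$. Here $u$ runs over the elements of $U$ with nonzero first entry, and $s$ runs over $\Z[1/3]^2\smallsetminus\{0\}$.
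\end{lem}

\begin{proof}
First replace $G$ by the series $G^0=\sum u(\tau)^{-c}$ over the primitive $u\equiv(0,1)$. The left side then unfolds to
\[
\sum_{y\neq0}y(\tau)^{-c}\sum_{x\bmod N\Z y,\ x\wedge y>0}\varphi\tbinom xy\,(x\wedge y)^{c-1}e(t\,x\wedge y).
\]
Write $y=ry_0$ with $r>0$ and $y_0\in\Z^2$ primitive, and write $x=\alpha x_0+\alpha'y_0$, where $x_0\in\Z^2$ and $x_0\wedge y_0=1$. The sum over $\alpha'\in\Z[1/3]/Nr\Z$ is $Nr$ times the integral over $\Q_3$. To the sum over $\alpha$ we apply the Lipschitz formula
\[
\sum_{\alpha\in\alpha_0+\Z,\ \alpha>0}\alpha^{c-1}e(t\alpha)=\frac{(c-1)!}{(-2\pi i)^c}\sum_{l\in\Z}\frac{e(-l\alpha_0)}{(t+l)^c}.
\]
The result is
\[
\frac{N(c-1)!}{(-2\pi i)^c}\sum_R\hat\varphi(R)\,\Bigl((t,1)R\tbinom\tau1\Bigr)^{-c},
\]
where $R\in M_2(\Z[1/3])$ runs over the matrices of rank one with nonzero first row.

Now $G=(2\pi i)^{-c}\sum_{d>0,\ 3\nmid d}d^{-c}\,G^0|\gamma_d$, where $\gamma_d\equiv\diag(d,d^{-1})\pmod N$. Replacing $G^0$ by $G^0|\gamma_d$ replaces $\varphi\tbinom xy$ by $\varphi\tbinom{x/d}{dy}$, and hence $\hat\varphi(R)$ by $\hat\varphi(dR)$. Finally, the pairs $(d,R)$ correspond bijectively to the pairs $\pm(u,s)$, by the conditions that $dR={}^tu\,s$ and that $u$ has content $d$.
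\end{proof}

\begin{prop}\label{prop:eis}
We have $\Theta(\xi(\cP_\chi))\sim\theta(T_\fm)(B_\nu\otimes B_0)$.
\end{prop}

\begin{proof}
Let $\varphi_{a,b}$ be the characteristic function of $\gamma_{a,b}M_{4\times2}(\Z_3)$ in $M_2(\Q_3)^2$. Its transform in both variables is
\[
\hat\varphi_{a,b}(R_1,R_2)=M^2\,e_3\bigl(-a\langle R_1,R_2\rangle/M^3\bigr)
\]
if $R_1,R_2\in M_2(\Z_3)$ and $R_2\equiv bR_1\pmod M$, and it is zero otherwise. Here $\langle R_1,R_2\rangle:=\det(R_1+R_2)-\det R_1-\det R_2$.

Take $R_i={}^tu_is_i$, so that $\langle R_1,R_2\rangle=(u_1\wedge u_2)(s_1\wedge s_2)$, and sum against $\bar\chi_2(a)\bar\chi_1(b)$. If $3\mid R_1$, then $\hat\varphi_{a,b}(R_1,R_2)$ depends only on $a$ and on $b$ modulo $M/3$, and the sum vanishes because $\chi_1$ is primitive. Otherwise the congruence $R_2\equiv bR_1$ means that $s_1,s_2\in U$, $u_2\equiv b'u_1$ and $s_2\equiv b''s_1$, with $b\equiv b'b''$. In particular $M$ divides both $u_1\wedge u_2$ and $s_1\wedge s_2$, and the sum over $a$ is a Gauss sum. Thus
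\[
\sum_{a,b}\bar\chi_2(a)\bar\chi_1(b)\,\hat\varphi_{a,b}({}^tu_1s_1,{}^tu_2s_2)\sim\kappa(u_1,u_2)\,\kappa(s_1,s_2),
\]
with a unit independent of the $u_i$ and $s_i$.

Let $\partial_i:=(2\pi i)^{-1}\partial/\partial t_i$ and $q=e(t)$. Lemmas \ref{lem:interior} and \ref{lem:poisson} now give
\[
\Res(\cP_\chi)\sim\Bigl[P(\partial_1,\partial_2)\,(2\pi i)^{-2c}\sum_{u_1,u_2}\frac{\kappa(u_1,u_2)}{u_1(t_1)^cu_2(t_2)^c}\Bigr]_{t_1=t_2=t}\otimes B_0,
\]
where $u_1$ and $u_2$ have nonzero first entries. The terms excluded by this condition form a series in $t_1$ alone plus a series in $t_2$ alone, both with Fourier coefficients $O(n^{c-1})$. Including them changes the $n$-th coefficient by $O(n^{\nu+c-1})=O(n^{w/2-1})$. By the binomial theorem,
\[
\bigl[P(\partial_1,\partial_2)\,u_1(t_1)^{-c}u_2(t_2)^{-c}\bigr]_{t_1=t_2=t}
=\frac{(c+\nu-1)!^2}{(-2\pi i)^\nu\,(c-1)!^2\,\nu!}\cdot\frac{(u_1\wedge u_2)^\nu}{(u_1(t)u_2(t))^{c+\nu}}.
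\]
Hence $\Res_n(\cP_\chi)=u\,a_n(B_\nu)B_0+O(n^{w/2-1})$ for all $n$, with a unit $u$. We apply $\theta(T_\fm)$, which preserves this error term, and conclude by \eqref{eq:reshecke}, Proposition \ref{prop:cusps}(1) and Lemma \ref{lem:growth}.
\end{proof}

The forms $B_m$ are twisted versions of the period kernels of Kohnen and Zagier \cite{KZ}, and their inner products are computed in the same way.

\begin{prop}\label{prop:Lvalues}
Let $(h,m)$ be $(f,\nu)$ or $(g,0)$, and put $r:=c+m$. Then
\[
\lambda_h(B_m)\sim L^{\rm alg}(h,\chi_1,r)\,L^{\rm alg}(h,\chi_2,c+r-1).
\]
\end{prop}

\begin{proof}
For $x\in\Q$, let $\Lambda(x,s)$ be the entire continuation of $\sum_na_n(h)e(nx)n^{-s}$. Integrating first in the horizontal direction, we find
\[
\int_\bH(\tau+x)^{-r}\,\overline{h(\tau)}\,(\operatorname{Im}\tau)^{2r-2}\,d\operatorname{Re}\tau\,d\operatorname{Im}\tau=\frac{(-2\pi i)^r(2r-2)!}{(r-1)!\,(4\pi)^{2r-1}}\,\Lambda(x,r).
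\]
The $\SL_2(\Z)$-orbits in the support of $\kappa$ are represented by $u_1=(0,d_1)$ and $u_2=\pm(Md_2,l)$, with $d_1,d_2>0$ and $l$ modulo $Md_2$. By \eqref{eq:parity} the two signs contribute equally. Unfolding therefore gives
\[
(B_m,h)\sim\pi^{1-c-2r}\,L(\chi_1\chi_2,c)\sum_{d\geq1}\frac{\chi_2(d)}{d^c}\sum_{l\bmod Md}\bar\chi_1(l)\,\Lambda\Bigl(\frac l{Md},r\Bigr).
\]
For $\operatorname{Re}s$ large, the inner sum with $s$ in place of $r$ is the Gauss sum of $\bar\chi_1$ times
\[
d^{1-s}\sum_n\frac{\chi_1(n)a_{dn}(h)}{n^s}=d^{1-s}L(h,\chi_1,s)\sum_{d'\mid d}\mu(d')\chi_1(d')\,d'^{\,2r-1-s}a_{d/d'}(h),
\]
where $\mu$ is the M\"obius function. We continue this identity to $s=r$ and sum over $d$. The result is
\[
L(h,\chi_1,r)\,L(h,\chi_2,c+r-1)\,/\,L(\chi_1\chi_2,c).
\]
By \eqref{eq:parity}, the two critical values have periods of opposite signs. The claim now follows from Proposition \ref{prop:elliptic}(2).
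\end{proof}

\section{Twisted $L$-values modulo $p$}\label{sec:nonvanishing}

We need the four $L$-values in Proposition \ref{prop:Lvalues} to be units for the same pair of characters. Non-vanishing modulo $p$ of twists of a single form was studied by means of modular symbols in \cite{AS,KS}. The proof below combines that approach with the Galois trace argument of Washington \cite{Was}.

\begin{prop}\label{prop:nonvanishing}
Let $h\in\{f,g\}$ have weight $d+2$, and let $1\leq s\leq d+1$. There is an integer $N_0$ prime to $3$ with the following property. If $M$ is a sufficiently large power of $3$ with $M\equiv1\pmod{N_0}$, then $L^{\rm alg}(h,\chi,s)$ is a $p$-adic unit for every primitive character $\chi$ modulo $M$.
\end{prop}

\begin{proof}
We may fix the parity of $\chi$. Let $\F$ be a finite field containing $\cO/\varpi$ and the cube roots of unity, and let $3^m$ be the number of roots of unity of $3$-power order in $\F$. Let $\Phi$ be the reduction of $\Phi_h^\epsilon$, with $\epsilon$ as in \S\ref{sec:elliptic}. Put
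\[
n(x):=\sm1x01,\qquad W:=\sm01{-1}0,\qquad P_x:=(X-xY)^{s-1}Y^{d-s+1}.
\]
For a primitive $3^m$-th root of unity $\zeta\in\F$, define
\[
\Phi_\zeta:=\sum_{b\bmod3^m}\zeta^b\,\Phi|n(b/3^m).
\]
If $\gamma\in\Gamma_0(3^{2m})$ has upper left entry $\alpha$, then $\Phi_\zeta|\gamma=\Phi_{\zeta^{\alpha^2}}$. Moreover $\Phi_\zeta|\diag(-1,1)=\epsilon\Phi_{\zeta^{-1}}$.

\emph{Step 1.} We claim that for each $\zeta$ there is a fraction $x=m_2/m_1$, with integers $m_1\equiv m_2\equiv1\pmod{3^{2m}}$, such that
\begin{equation}\label{eq:witness}
(\Phi_\zeta|W-\Phi_\zeta)\{-1,-x\}(P_0)\neq0.
\end{equation}
Suppose not. The symbol $\Phi_\zeta|W-\Phi_\zeta$ is invariant under $\Gamma(3^{2m})$, and it kills $P_0$ on every path between two points in the orbit of $-1$. This group acts irreducibly on $\cM_d(\F)$, so the symbol vanishes on all such paths. Hence the class $[\Phi_\zeta]$ in
\[
\varinjlim_iH^1(\Gamma(3^i),\cM_d(\F)^\vee)
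\]
is fixed by $W$. It is also multiplied by $\zeta^{-1}$ under $n(3^{-m})$. These two matrices generate $\SL_2(\Z[1/3])$, in which $n(3^{-m})$ is conjugate to its ninth power. Since $\zeta^8\neq1$, we get $[\Phi_\zeta]=0$.

Every unit modulo $3^m$ is $\pm$ a square, so the same holds for all primitive $\zeta$. Summing over them gives $3[\Phi]=\sum_{b\bmod3}[\Phi]|n(b/3)$. Thus $[\Phi]$ is fixed by $n(1/3)$, and hence by $\SL_2(\Z[1/3])$. As $p\nmid\#\SL_2(\Z/3^i)$, it follows that $[\Phi]$ is the translate by $\diag(3,1)$ of a class of level one. Proposition \ref{prop:elliptic}(3) then gives $[\Phi]=0$. So $\Phi$ is a nonzero boundary symbol, contrary to the irreducibility of $\bar\rho_h$.

\emph{Step 2.} Choose such an $x$ for each $\zeta$, and let $N_0$ be the product of $p$ and all the integers $m_1,m_2$ which occur. Let $M\geq3^{2m}$ be a power of $3$ with $M\equiv1\pmod{N_0}$. Suppose that $L^{\rm alg}(h,\chi,s)$ is not a unit. By Birch's formula,
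\[
\sum_{a'\bmod M}\bar\chi(a')\,\Phi\{a'/M,\infty\}(P_{a'/M})=0\quad\text{in }\overline\F.
\]
Multiply by $\chi(a)$, where $a\equiv1\pmod{3^{m}}$, and take the trace from $\F(\chi)$ to $\F$. Only the terms with $a'\equiv\pm a\pmod{M/3^m}$ survive, and the two signs contribute equally. With $\zeta:=\bar\chi(1+M/3^m)$, we obtain
\begin{equation}\label{eq:trace}
\Phi_\zeta\{a/M,\infty\}(P_{a/M})=0.
\end{equation}

Let $x$ be either $1$ or the fraction chosen for $\zeta$, and put
\[
a:=(1-M)x,\qquad\gamma:=\begin{pmatrix}(1-M)/x&2-M\\-M&a\end{pmatrix}.
\]
Then $a$ is an integer divisible by $p$, and $\gamma\in\Gamma_1(3^{2m})$ is congruent to $W$ modulo $p$. Moreover $\gamma(a/M)=\infty=W(0)$ and $\gamma(-x)=1/x=W(-x)$. Splitting the path in \eqref{eq:trace} at $-x$ and applying $\gamma$ to the first part, we get
\[
(\Phi_\zeta|W)\{0,-x\}(P_0)+\Phi_\zeta\{-x,\infty\}(P_0)=0.
\]
The difference of these relations for the two values of $x$ contradicts \eqref{eq:witness}.
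\end{proof}

\begin{cor}\label{cor:generator}
There is $\xi\in\gr H$ such that $\Theta(\xi)$ generates $S_f\otimes S_g$ over $\T_f\otimes\T_g$.
\end{cor}

\begin{proof}
Choose $M$ which satisfies Proposition \ref{prop:nonvanishing} for the four pairs $(h,s)$ in Proposition \ref{prop:Lvalues}. Choose $\chi_1,\chi_2$ satisfying \eqref{eq:parity}, and let $\xi:=\xi(\cP_\chi)$. By Propositions \ref{prop:eis} and \ref{prop:Lvalues}, $(\lambda_f\otimes\lambda_g)(\Theta(\xi))$ is a unit. So $\Theta(\xi)$ is nonzero modulo the maximal ideal of the local ring $\T_f\otimes\T_g$, over which $S_f\otimes S_g$ is free of rank one.
\end{proof}

\section{Proofs of Theorems \ref{thm:theta} and \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
(1) Let $C$ be the reduction modulo $\varpi$ of the cokernel of $\Theta\colon H\to S_f\otimes H_g$. By Proposition \ref{prop:image} and the exactness of $\gr$, the image of $\gr H$ in $S_f\otimes S_g$ is a $\T_f\otimes\T_g$-submodule. It contains a generator by Corollary \ref{cor:generator}. Hence $\gr C=0$.

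On the other hand, every Jordan--H\"older factor of the Galois module $C$ is isomorphic to the irreducible representation $\bar\rho_g(-\nu)$, and $\gr\bar\rho_g(-\nu)\neq0$. Therefore $C=0$ and $\Theta$ is surjective. Since $H/H^{\st}$ is torsion-free, \eqref{eq:rank} shows that the kernel is $H^{\st}$.

(2) By Schur's lemma, the Galois equivariant map $\Theta\Theta_1^t$ is given on the $g$-eigenspace by $y\mapsto\phi\otimes y$ for some $\phi\in S_f$. We compute $\phi$ on $\gr$. Poincar\'e duality induces Serre duality between the graded pieces of degrees $\nu$ and $k+j-1$. By the second projection in Lemma \ref{lem:koszul} and the definition of $\cl$, the map $\Theta_1^t$ therefore sends $g\in\gr H_g$ to a unit multiple of $\xi(\cP_g)$. Proposition \ref{prop:g} gives $\phi\sim\cR_g'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:theta}(1), we have $\Theta(\Yos_{f,g})=f\otimes y$, where $y\in H_g$ is a $g$-eigenvector not divisible by $\varpi$. The map
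\[
\vartheta:=(\lambda_f\otimes1)\circ\Theta\colon H\longrightarrow H_g
\]
is surjective, and both lattices are self-dual. Hence $x:=\vartheta^t(y)\in H$ is not divisible by $\varpi$. By Lemma \ref{lem:hecke}, $x$ is a $\theta_{f,g}$-eigenvector.

The endomorphism $\vartheta\Theta_1^t$ of $H_g\otimes K$ is a scalar on each Hecke eigenspace, so it is equal to its transpose $\Theta_1\vartheta^t$. By Theorem \ref{thm:theta}(2) and Lemma \ref{lem:rankin}, the scalar on the $g$-eigenspace is a unit multiple of $\cL(f,g)$. Proposition \ref{prop:image} now gives
\[
\Theta(x)=f\otimes\Theta_1\vartheta^t(y)\sim\cL(f,g)\,f\otimes y.
\]
Thus $x\sim\cL(f,g)\,\Yos_{f,g}$, which proves the theorem.
\end{proof}

\section{Applications}

\subsection{Congruences of Yoshida type}

\begin{proof}[Proof of Theorem \ref{thm:congruence}]
Let $T\in\T$ annihilate $S_{j,k}$. By Theorem \ref{thm:petersen} it annihilates $H^{\st}$. Choose $x\in H$ with $x-\Yos_{f,g}\in H^{\st}\otimes K$. Then
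\[
\theta_{f,g}(T)\,\Yos_{f,g}=Tx\in H,
\]
so $\cL(f,g)$ divides $\theta_{f,g}(T)$ by Theorem \ref{thm:main}. This is the first assertion.

The image of $\T$ in $\mathrm{End}(S_{j,k})$ is reduced, and it is finite and flat over $\cO$. If $\varpi\mid\cL(f,g)$, then $\theta_{f,g}$ defines a maximal ideal of this algebra. Any minimal prime contained in it gives an eigenform $F$ as required. If $F$ is unique, then the corresponding local factor is $\cO$, and the last assertion follows.
\end{proof}

\begin{ex}
Let $(j,k)=(20,5)$, so that $g=q-288q^2+\cdots\in S_{22}$ and $\cR_g=-\frac5{48}q+283q^2+\cdots$. The eigenforms $f,f'\in S_{28}$ have $a_2=-4140\pm108\sqrt{18209}$, and $\lambda_f\sim a_2-a_2(f')a_1$. Hence
\[
\cL(f,g)\sim593+45\sqrt{18209},
\]
a number of norm $-2^3\cdot7\cdot13^2\cdot17\cdot227$. We obtain a congruence in $S_{20,5}$ modulo a prime above $227$.

For $(j,k)=(20,3)$ the same computation gives $\cL(f,g)\sim223\pm5\sqrt{144169}$, of norm $-2^6\cdot3^3\cdot11^2\cdot17$. No prime larger than $w=24$ occurs, in agreement with $S_{20,3}=0$ \cite{Pet}.
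\end{ex}

\subsection{Selmer groups}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
We may assume that $\cL:=\cL(f,g)$ is not a unit. Let $A$ be the localization at $\fm$ of the image of $\T'$ in $\mathrm{End}(S_{j,k})$. Theorem \ref{thm:congruence} gives an ideal $I\subset A$ with $A/I=\cO/\cL$. The representations $\rho_F$ define a representation $\rho$ over $A\otimes K$ of the Galois group $G_{\Q,p}$ of the maximal extension unramified outside $p$ and $\infty$. Its trace lies in $A$ and is congruent modulo $I$ to the trace of $\rho_f\oplus\rho_g(-\nu)$.

The two residual constituents are absolutely irreducible and distinct. By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC}, we have in a suitable basis
\[
\rho(A[G_{\Q,p}])=\begin{pmatrix}M_2(A)&M_2(B)\\M_2(C)&M_2(A)\end{pmatrix},
\]
where $B,C\subset A\otimes K$ are finitely generated $A$-modules with $BC\subset I$. The diagonal blocks reduce modulo $I$ to $\rho_f$ and $\rho_g(-\nu)$. Since each $\rho_F$ is irreducible, $B$ is faithful. Its Fitting ideal is therefore zero, and so is that of $B/IB$ over $\cO/\cL$. Hence
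\[
\operatorname{length}\Hom_A(B,A/I)=\operatorname{length}B/IB\geq\operatorname{ord}_\varpi\cL.
\]

We have $\Hom(\rho_g(-\nu),\rho_f)=\rho_{f,g}$. Applying a homomorphism $B\to A/I$ to the upper right block gives an injection
\[
\Hom_A(B,A/I)\hookrightarrow H^1(G_{\Q,p},\rho_{f,g}/\cL),
\]
and each of the resulting extensions is a quotient of the direct sum of $\rho_f$ and the lattice $B^2\oplus A^2$ in $\rho$ \cite[Theorems 1.5.5 and 1.5.6]{BC}. These extensions are thus Fontaine--Laffaille at $p$, with weights in $[0,p-2]$. An extension of the reductions of two free Fontaine--Laffaille modules lifts to an extension of the modules themselves (see \cite[\S4]{BK} and \cite[\S2]{DFG}). So the classes satisfy the Bloch--Kato condition at $p$, and they are unramified at all other primes. Finally, $H^1(\Q,\rho_{f,g}/\cL)$ injects into $H^1(\Q,\rho_{f,g}\otimes K/\cO)$, because $\bar\rho_f\not\cong\bar\rho_g(-\nu)$.
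\end{proof}

\end{document}
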